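\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Soliton resolution for the wave-Hartree equation]
{Soliton Resolution for the Focusing Energy-critical Wave-Hartree Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of $u_{tt}-\Delta u=(|x|^{-4}\ast u^2)u$ that stay
bounded in the energy space, with no restriction on their size. In dimensions
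$d=5,6$ we prove that each of them decomposes, continuously in time, into
radiation and finitely many decoupled ground states. In every dimension
$d\ge5$ we prove a decomposition into radiation and stationary solutions
outside a set of times of density zero, and we deduce scattering below the
ground state. The same decompositions describe type II blow-up for the
focusing energy-critical Klein-Gordon-Hartree equation. The main step is a
Liouville theorem for non-radiative solutions. Its proof uses neither a local
energy law nor modulation theory.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Cauchy problem for the focusing energy-critical wave-Hartree
($m=0$) and Klein-Gordon-Hartree ($m=1$) equations
\begin{equation}\label{eq}
\begin{cases}
\ddot u-\Delta u+mu=(V\ast u^2)u,\qquad (t,x)\in\R\times\R^d,\quad d\ge5,\\
\vec u(0)=(u_0,u_1).
\end{cases}
\end{equation}
Here $V(x)=|x|^{-4}$, $\vec u=(u,\dot u)$, and $u$ is real-valued and radial.
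The conserved energy is
\[
E(\vec u)=\tfrac12\big(\|\dot u\|_2^2+\|\nabla u\|_2^2+m\|u\|_2^2\big)
-\tfrac14D(u),\qquad D(u)=\int(V\ast u^2)u^2\,dx .
\]
The scaling $f_\lambda(x)=\lambda^{-(d-2)/2}f(x/\lambda)$ preserves
$\|\nabla f\|_2$ and $D(f)$. By a \emph{soliton} we mean a nonzero radial
$Q\in\dot H^1$ with $-\Delta Q=(V\ast Q^2)Q$. The basic example is the ground
state $W=c_d(1+|x|^2)^{-(d-2)/2}$. The soliton resolution conjecture predicts
that every solution of bounded energy norm splits asymptotically into
radiation and rescaled solitons.

For the Klein-Gordon equation with nonlinearity $(|x|^{-\gamma}\ast u^2)u$,
small data scattering goes back to Mochizuki \cite{Mo}. C.~Miao and Zheng
\cite{MZh} treated large data for $2<\gamma<\min(d,4)$, including radial data
below the ground state in the focusing case. At the critical exponent
$\gamma=4$, scattering for the defocusing wave equation is due to Miao, Zhang
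and Zheng \cite{MZZ}. From it Q.~Miao and Zheng \cite{MiZ} derived scattering
for the defocusing Klein-Gordon equation, by the method of \cite{IMN}. Their
paper is our starting point. In all of these results the solutions disperse
and no soliton is present.

Much more is known for the local equation $\ddot u-\Delta u=|u|^{4/(d-2)}u$.
Kenig and Merle \cite{KM} found the scattering threshold. Radial soliton
resolution was proved by Duyckaerts, Kenig and Merle in odd dimensions
\cite{DKM3,DKModd}, in dimensions four and six in \cite{DKMM,CDKM}, and by
Jendrej and Lawrie \cite{JL} for all $d\ge4$. Without symmetry, resolution
holds along a sequence of times \cite{DJKM}, and a counterexample to
resolution with fixed profiles is given in the preprint \cite{CHS}.

For the focusing energy-critical Hartree equation of Schr\"odinger type, the
dynamics has been described below the ground state energy \cite{MXZ,LMZ}, at
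that energy \cite{MWX}, and slightly above it \cite{LLX}. Two-bubble solutions
are constructed in \cite{JLX}. We know of no earlier resolution theorem for
data of arbitrary size for a focusing energy-critical Hartree equation, even
along a sequence of times.

The convolution creates three difficulties. First, there is no local energy
law. With $\Psi=V\ast u^2$, the balance law for the energy density has the
source term $\frac14(\Psi\partial_tu^2-u^2\partial_t\Psi)$, which has no sign.
Thus the flux arguments that remove self-similar concentration in
\cite{JK,DJKM} are not available. Second, the solution outside a light cone
depends on the solution inside it, so one cannot truncate the data as in the
channel of energy method. Third, the solitons do not solve a second order
ordinary differential equation, and for $d\ge7$ there are solitons other than
$\pm W_\lambda$.

Let $\HH=\HH_0$ and $\HH_1$ be the radial subspaces of $\dot H^1\times L^2$
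and $H^1\times L^2$.

\begin{definition}[solution]
A solution of \eqref{eq} on an interval $I\ni0$ is a function with
$\vec u\in C(I;\HH_m)$ and $u\in L^3_{loc}(I;L^{6d/(3d-8)})$ that satisfies
Duhamel's formula. Its maximal forward lifespan is $[0,T_+)$. We put
\[
\sigma(t)=t\ \text{ if }T_+=\infty,\qquad \sigma(t)=T_+-t\ \text{ if }T_+<\infty .
\]
A measurable set $\mathcal E\subset[0,T_+)$ has \emph{density zero} if
$|\{t'\in\mathcal E:\sigma(t)\le\sigma(t')\le2\sigma(t)\}|=o(\sigma(t))$ as
$t\to T_+$.
\end{definition}

We study solutions such that
\begin{equation}\label{hyp}
M:=\sup_{0\le t<T_+}\|\vec u(t)\|_{\HH}<\infty,\qquad
\text{and } T_+<\infty\text{ if }m=1 .
\end{equation}
A \emph{radiation term} $\vec u_{\rad}(t)$ is a radial finite energy solution
of the free wave equation if $T_+=\infty$, and a fixed element of $\HH_m$ if
$T_+<\infty$. The main theorem is the following.

\begin{theorem}[Soliton resolution]\label{main}
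Let $d\in\{5,6\}$ and let $u$ be a radial solution of \eqref{eq} satisfying
\eqref{hyp}. There are a radiation term $\vec u_{\rad}$, an integer $N\ge0$,
signs $\iota_j\in\{\pm1\}$ and continuous functions $\lambda_j(t)>0$ such that,
as $t\to T_+$,
\[
\Big\|\vec u(t)-\vec u_{\rad}(t)-\sum_{j=1}^N\big(\iota_jW_{\lambda_j(t)},0\big)
\Big\|_{\HH}+\sum_{j=1}^N\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\longrightarrow0,
\]
where $\lambda_{N+1}=\sigma$. If $T_+<\infty$, then $N\ge1$.
\end{theorem}

The range of dimensions is sharp. For $d\ge7$ there is a sign-changing soliton
(Lemma \ref{nodal}), so the statement fails for $m=0$. If all solitons are
admitted, we obtain the following.

\begin{theorem}\label{alld}
Let $d\ge5$ and let $u$ be a radial solution satisfying \eqref{hyp}. There is
a radiation term $\vec u_{\rad}$ with the following properties.

{\rm(i)} There is a set $\mathcal E$ of density zero such that every sequence
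$t_n\to T_+$ outside $\mathcal E$ has a subsequence along which
\begin{equation}\label{seq}
\Big\|\vec u(t_n)-\vec u_{\rad}(t_n)-\sum_{j=1}^N\big(Q^j_{\lambda_{j,n}},0\big)
\Big\|_{\HH}\to0,\qquad \lambda_{1,n}\ll\dots\ll\lambda_{N,n}\ll\sigma(t_n),
\end{equation}
for some solitons $Q^1,\dots,Q^N$. If $T_+<\infty$, then $N\ge1$.

{\rm(ii)} Suppose that
\begin{equation}\label{fin}
\text{up to scaling, only finitely many solitons satisfy }\|\nabla Q\|_2\le M .
\end{equation}
Then the conclusion of Theorem \ref{main} holds with fixed solitons $Q^j$ in
place of $\iota_jW$.
\end{theorem}

\begin{corollary}[Ground state threshold]\label{thr}
Let $d\ge5$ and let $u$ be a radial solution with
$\limsup_{t\to T_+}\|\nabla u(t)\|_2<\|\nabla W\|_2$. Then $T_+=\infty$, and
$u$ scatters if $m=0$. The hypothesis holds if
$E(u_0,u_1)<\frac14\|\nabla W\|_2^2$ and $\|\nabla u_0\|_2<\|\nabla W\|_2$.
\end{corollary}

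\begin{remark}
We do not know whether \eqref{fin} holds for all $M$ when $d\ge7$. In those
dimensions the statement for all times is therefore conditional, while
Theorem \ref{alld}(i) and Corollary \ref{thr} are not. We make no claim about
the asymptotics of global solutions when $m=1$.
\end{remark}

We outline the proof. As in \cite{DKModd}, the problem is reduced to the
rigidity of non-radiative solutions. We carry out the reduction by regarding
\eqref{eq} as a linear equation with a potential of size $O(|x|^{-2})$ and
integrating along characteristics from infinity. Every limit of rescalings of
$u$ is then defined for all times, is non-radiative, and satisfies a virial
\emph{inequality}: bubbles that collapse to the origin in the limit leave a
defect of favorable sign. We call such a limit a critical element if it is not
stationary.

To exclude critical elements we first show that their outermost scale is
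$O(|t|^\alpha)$ for some $\alpha<1$. In even dimensions this requires ruling
out a scale-invariant tail, which is a known obstacle for the local equation
\cite{CDKM}. We rule it out using the positivity of $V\ast u^2$. We then pass
to a slow time limit, in which the solution becomes a single soliton of scale
$\lambda(\tau)$ and the virial inequality becomes $\lambda''\ge0$. This
contradicts sublinear growth. The virial functional was used to prevent
repeated collisions in \cite{JL}, together with a modulation analysis of the
bubbles. Our argument needs no information on the linearized operator or on
the interaction of bubbles.

Section 2 contains the local theory, the elliptic facts, and the linear theory
of non-radiative waves. In Section 3 we extract the radiation and the
profiles. In Section 4 we prove Theorem \ref{alld}(i) and Corollary \ref{thr},
and reduce the other statements to the absence of critical elements. That
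absence is proved in Section 5.

\section{Preliminaries}

\subsection{Notation}
Norms and energies of radial functions are computed with the measure
$r^{d-1}dr$. Put $a=\frac{d-2}2$ and $r=|x|=e^s$. To a radial function $u$ we
associate
\[
q=r^au,\qquad w=r^{1/2}q,\qquad \phi_\pm=(\partial_t\pm\partial_r)w .
\]
We view these as functions of $r$ or of $s$, so that $q_s=rq_r$, and we write
$\nabla q=(q_t,q_r)$. Let
\[
\|\vec u\|_{\HH(R_1,R_2)}^2=\int_{R_1<r<R_2}\big(r^2q_t^2+q_s^2+a^2q^2\big)\,ds .
\]
Then $\|\vec u\|_{\HH(0,\infty)}=\|\vec u\|_\HH$, and $u\mapsto q$ identifies
radial $\dot H^1$ with $H^1(\R)$. In particular
$\|q\|_\infty+\|\phi_\pm\|_{L^2(dr)}\lesssim\|\vec u\|_\HH$. Since
$w_r=r^{-1/2}(q_s+q/2)$, expanding the square gives
\begin{equation}\label{ext}
\|\vec u\|_{\HH(R,\infty)}\lesssim\|\phi_+\|_{L^2(R,\infty)}
+\|\phi_-\|_{L^2(R,\infty)}+|q(R)| .
\end{equation}
In polar coordinates,
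\[
v:=r^2(V\ast u^2)=k\ast q^2,\qquad
k(s)=\int_{S^{d-1}}\frac{d\omega}{(2\cosh s-2\omega_1)^2},\qquad
D(u)=\int vq^2\,ds,
\]
where $k\ast$ is convolution in $s$. The kernel $k$ is even, positive and
integrable. It is comparable to $e^{-2|s|}$ for $|s|\ge1$, and for all $s$ if
$d\ge6$. Thus $0\le v\lesssim\|q\|_\infty^2$. If uniformly bounded functions
$q_n$ converge locally uniformly, then so do the potentials $k\ast q_n^2$.
Equation \eqref{eq} becomes
\[
\LL q=(v-mr^2)q,\qquad \LL:=r^2\partial_t^2-\partial_s^2+a^2,
\]
and for any $q$ we have
\begin{equation}\label{oned}
(\partial_t\mp\partial_r)\phi_\pm=w_{tt}-w_{rr}=r^{-3/2}(\LL q-bq),
\qquad b:=a^2-\tfrac14 .
\end{equation}
Fix a smooth $\chi$ with $1_{[0,1]}\le\chi\le1_{[0,2]}$, and put
$\chi_R=\chi(r/R)$.

\subsection{Strichartz estimate and virial identity}
The space $S=L^3_tL_x^{6d/(3d-8)}$ is wave admissible at the energy level
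\cite{KT}, and the same Strichartz estimate holds for $m=1$. The H\"older and
Hardy-Littlewood-Sobolev inequalities give
$\|(V\ast(fg))h\|_{L^1_tL^2_x}\lesssim\|f\|_S\|g\|_S\|h\|_S$. The usual
contraction argument therefore gives a unique maximal solution with conserved
energy. The solution exists, and has small $S$-norm, on any interval on which
the free evolution has small $S$-norm. Two consequences follow.
\begin{enumerate}
\item[(L1)] If $\vec u(t_n)$ converges in $\HH_m$ for some $t_n\to T_+$, then
$T_+=\infty$.
\item[(L2)] If $m=0$ and $\|\vec u(t_n)-\vec u_L(t_n)\|_\HH\to0$ for a free wave
$u_L$ and some $t_n\to\infty$, then $\|\vec u(t)-\vec u_L(t)\|_\HH\to0$ as
$t\to\infty$.
\end{enumerate}
The nonlinearity is locally in $L^1_tL^2_x$, so multiplier identities are
justified by approximation. With
\[
I_R=-\int\chi_Rr^2q_tq_s\,ds,\qquad J_R=\int\chi_Rr^2q_tq\,ds,
\]
integration by parts gives
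\begin{align}
I_R'&=\int\chi_Rr^2q_t^2\,ds+\mathcal R_R+m\int\chi_Rr^2qq_s\,ds,\label{vir}\\
J_R'&=\int\chi_R\big(r^2q_t^2-q_s^2-a^2q^2+vq^2-mr^2q^2\big)ds
-\int(\chi_R)_s\,qq_s\,ds,\label{equi}
\end{align}
where
\[
\mathcal R_R=\frac12\int(\chi_R)_s\big(r^2q_t^2+q_s^2-a^2q^2\big)ds-\mathcal B_R(q),
\qquad \mathcal B_R(q)=\int\chi_R\,vqq_s\,ds .
\]

\begin{lemma}\label{err}
The functional $\mathcal B_R$ is sequentially weakly continuous on $H^1(\R)$.
If $\|\vec u\|_\HH\le M$, then
$|\mathcal R_R|\lesssim_M\sup_{r\ge R}(|q|+r|\nabla q|)^2$.
\end{lemma}

\begin{proof}
Since $k$ is even, $\int(k\ast g)g_s\,ds=0$ for $g\in H^1(\R)$. Taking $g=q^2$
gives $\mathcal B_R=-\int(1-\chi_R)vqq_s\,ds$. The bound follows because
$\int v\,ds\lesssim M^2$. Taking $g=\chi_Rq^2$ gives
\[
2\mathcal B_R=\int\big[k\ast((1-\chi_R)q^2)\big](\chi_Rq^2)_s\,ds
-\int(\chi_R)_s\,vq^2\,ds .
\]
Along a weakly convergent sequence the last integral converges, and
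$(\chi_Rq^2)_s$ converges weakly in $L^2$. On $\{r\le2R\}$ the bracket converges
pointwise and is $O(e^{2s})$, so it converges strongly in $L^2(ds)$ there.
\end{proof}

\subsection{Stationary solutions}
Solitons correspond to the nonzero solutions $q\in H^1(\R)$ of
\begin{equation}\label{stat}
-q''+a^2q=(k\ast q^2)q .
\end{equation}
They satisfy $\|\nabla Q\|_2^2=D(Q)$. We use two known facts, both found in
\cite{DY}; see also \cite{MWX}. The sharp inequality
\begin{equation}\label{sharp}
D(f)\le\|\nabla W\|_2^{-2}\,\|\nabla f\|_2^4
\end{equation}
holds on $\dot H^1$, and every positive soliton equals $W_\lambda$ for some
$\lambda>0$. From \eqref{sharp} and
$a^2\int q^2\le\|k\|_1\|q\|_\infty^2\int q^2$ we see that every soliton obeys
\begin{equation}\label{low}
\|\nabla Q\|_2\ge\|\nabla W\|_2,\qquad \|r^aQ\|_\infty\ge a\|k\|_1^{-1/2}.
\end{equation}

\begin{lemma}\label{class}
If $d\in\{5,6\}$, every soliton is of the form $\pm W_\lambda$.
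\end{lemma}

\begin{proof}
Write $x=e^{-2|s|}$. For $d=6$, Newton's theorem gives $k=c_0x$. For $d=5$,
\[
k=\frac{|S^3|}4\int_{-1}^1\frac{(1-\xi^2)\,d\xi}{(\cosh s-\xi)^2}
=|S^3|\Big(\cosh s\,\log\coth\frac{|s|}2-1\Big)
=c_0\sum_{j\ge1}\frac{3j}{4j^2-1}x^j .
\]
In both cases $c_0>0$ and
\begin{equation}\label{kb}
k\ge c_0x,\qquad |k'|\le\frac{2c_0x}{1-x}.
\end{equation}
It suffices to show that a nonzero solution of \eqref{stat} has no zero.
Suppose, after a translation, that $q(0)=0$. Let
$G=\operatorname{sgn}(s)(1-e^{-4|s|})$ and multiply \eqref{stat} by $2Gq'-G'q$.
Since $G'''=16G'$ away from $0$ and $q(0)=0$, integration by parts and
symmetrization give
\begin{equation}\label{mor}
(8-2a^2)\int G'q^2\,ds+\iint\mathcal K(s,s')\,q(s)^2q(s')^2\,ds\,ds'=0,
\end{equation}
where
\[
\mathcal K=\big(G'(s)+G'(s')\big)k(s-s')+\tfrac12\big(G(s)-G(s')\big)k'(s-s').
\]
For $d=5$ the integration by parts in the nonlocal term is justified by
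truncating $k$ from above, since $sk'(s)$ is bounded.

Now let $x=e^{-2|s-s'|}$ and $p=e^{-2|s|-2|s'|}$. If $ss'>0$, then
$G'(s)+G'(s')=4p(1+x^2)/x$ and $|G(s)-G(s')|=p(1-x^2)/x$. By \eqref{kb},
\[
\mathcal K\ge c_0p\,(3-x+4x^2)\ge\tfrac52c_0p .
\]
If $ss'<0$, then $x=p$ and $|G(s)-G(s')|\le2(1-x)$, so $\mathcal K\ge-2c_0p$.
With $m_\pm=\int_{\pm s>0}e^{-2|s|}q^2\,ds$, the double integral in \eqref{mor}
is at least $c_0\big(\frac52(m_+^2+m_-^2)-4m_+m_-\big)>0$. Since $a\le2$, this
is a contradiction.
\end{proof}

The next lemma serves only to show that Theorem \ref{main} is sharp. Its proof
follows an idea of Ghimenti and Van Schaftingen \cite{GV}.

\begin{lemma}\label{nodal}
If $d\ge7$, there is a sign-changing soliton.
\end{lemma}

\begin{proof}
Write $\|q\|^2=\int(q'^2+a^2q^2)$ and $D(q)=\int(k\ast q^2)q^2$. Let
$\omega=r^aW=c_d(2\cosh s)^{-a}$ and $C_*=\|\omega\|^{-2}$, and let $C_o$ be the
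supremum of $D$ over odd $q$ with $\|q\|=1$. For
$q=\omega(\cdot-L)-\omega(\cdot+L)$ and $L$ large,
\[
\|q\|^2=2\|\omega\|^2+O(Le^{-2aL}),\qquad D(q)\ge2D(\omega)+ce^{-4L}-O(Le^{-2aL}).
\]
As $a>2$, it follows that $C_o>C_*/2$.

Let $q_n\rightharpoonup q$ be a maximizing sequence and put $\theta=\|q\|^2$.
The restrictions $g_n^\pm$ of $q_n-q$ to the two half-lines lie in $H^1(\R)$,
tend to zero locally uniformly, and satisfy $\|g_n^\pm\|^2\to(1-\theta)/2$. Hence
$D(q_n)=D(q)+D(g_n^+)+D(g_n^-)+o(1)$, and \eqref{sharp} gives
$C_o\le C_o\theta^2+\frac12C_*(1-\theta)^2$. This forces $\theta=1$, so $q$ is a
maximizer. Both sides of \eqref{stat} are odd when $q$ is odd, so a multiple of
$q$ solves \eqref{stat}.
\end{proof}

\subsection{Non-radiative waves}
Let $\Pi=\R\times(0,\infty)$ and $\Gamma=\{(t,r)\in\Pi:|t|\le r\}$. For
$\tau\ge0$ and $\rho>0$ let
\[
\Omega_{\tau,\rho}=\{(t,r):r\ge\rho,\ |t|\le r+\tau\}.
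\]
Each of these sets contains, with a point $(t,r)$, the two rays
$(t\mp(r'-r),r')$, $r'\ge r$.

\begin{definition}
Let $\Omega=\Pi$ or $\Gamma$, $q\in C^1(\Omega)$ and $F\in C(\Omega)$. Assume that
$|q|+|F|\lesssim r^{1/4}$ on each $\Omega_{\tau,\rho}\subset\Omega$. We call $q$ a
\emph{non-radiative solution} of $\LL q=F$ if, on $\Omega$,
\begin{equation}\label{NR}
\phi_\pm(t,r)=\pm\int_r^\infty(F-bq)\big(t\mp(r'-r),r'\big)\,\frac{dr'}{r'^{3/2}} .
\end{equation}
\end{definition}

By \eqref{oned}, this says that $\LL q=F$ and that $\phi_\pm$ tends to zero along
the corresponding rays. The notion is invariant under
$q\mapsto q(\lambda t,\lambda r)$ and, on $\Pi$, under time translations. From
\eqref{NR} we get
\begin{equation}\label{grad}
r|\nabla q(t,r)|\lesssim\sup_{\pm,\ r'\ge r}\,(r/r')^{1/4}\,
(|q|+|F|)\big(t\mp(r'-r),r'\big).
\end{equation}
We record two further facts. The first follows from \eqref{grad}, the
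Arzel\`a-Ascoli theorem and dominated convergence in \eqref{NR}. The second is
finite speed of propagation for the linear equation \eqref{oned}.
\begin{enumerate}
\item[(C)] Let $q_n$ be non-radiative solutions of $\LL q_n=F_n$, with the
bounds in the definition uniform in $n$. Then a subsequence converges locally
uniformly. If also $F_n\to F$ locally uniformly, the convergence holds in
$C^1_{loc}(\Omega)$ and the limit is a non-radiative solution of $\LL q=F$.
\item[(U)] A $C^1$ solution of $\LL q=vq$, with $v$ bounded and $q=q_t=0$ at
$t=0$, vanishes where $r\ge|t|$.
\end{enumerate}

The next estimate carries smallness into the interior of the light cone.

\begin{lemma}\label{harnack}
Let $q$ be a bounded non-radiative solution of $\LL q=vq$ on $\Pi$, with $v$
bounded. There is $B=B(d,\|v\|_\infty)\ge1$ such that for all $T>0$
\[
|q(t,r)|\le2\max(1,T/r)^B\sup_{\Omega_{0,T}}|q|,\qquad |t|\le T,\ r>0 .
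\]
In particular, if $q=0$ on $\Gamma$ then $q\equiv0$.
\end{lemma}

\begin{proof}
For $0<\rho\le T$ let $H(\rho)$ be the supremum of $|q|$ on $\Omega_{T-\rho,\rho}$.
By \eqref{grad}, $|q_r|\le CH(\rho)/\rho$ on that set. Let $\rho'=(1-\eta)\rho$.
Increasing $r$ by $\eta\rho$ moves any point of $\Omega_{T-\rho',\rho'}$ into
$\Omega_{T-\rho,\rho}$. Hence
\[
H(\rho')\le H(\rho)+\frac{C\eta}{1-\eta}H(\rho').
\]
For a small fixed $\eta$ this gives $H(\rho')\le2H(\rho)$. By iteration,
$H(\rho)\le2(T/\rho)^BH(T)$. Finally, if $|t|\le T$ then
$(t,r)\in\Omega_{T-\rho,\rho}$ with $\rho=\min(r,T)$.
\end{proof}

For even $d$ let $Z=T_a(t/r)$, where $T_a(\cos\theta)=\cos a\theta$ is the
Chebyshev polynomial. For odd $d$ let $Z=0$. The special solutions in the next
proof are the ones familiar from exterior energy estimates \cite{KLLS}.

\begin{lemma}\label{free}
Let $q$ be a non-radiative solution of $\LL q=0$ on $\Omega$.

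{\rm(i)} If $\Omega=\Gamma$ and $|q|\lesssim e^{|s|/4}$, then $q$ is a multiple of
$Z$. Conversely, $Z$ is such a solution.

{\rm(ii)} If $\Omega=\Pi$ and $|q|\lesssim((1+|t|+r)/r)^{5/4}$, then $q=0$.
\end{lemma}

\begin{proof}
For each integer $0\le n\le a$ put
\[
p_n=\sum_{0\le i\le n/2}c_i\,t^{n-2i}r^{2i-a},\qquad c_0=1,\quad
4i(a-i)c_i=-(n-2i+2)(n-2i+1)c_{i-1}.
\]
Then $\LL p_n=0$. On each $\Omega_{\tau,\rho}$ the function $p_n$ is bounded and
its $\phi_\pm$ are $O(r^{-1/2})$, so $p_n$ is non-radiative. If $a$ is an
integer, $p_a$ is a polynomial in $t/r$ that solves Chebyshev's equation, so it
is a nonzero multiple of $Z$.

We claim that $q$ is a linear combination of the $p_n$. It suffices to work in
the interior of one set $\Omega_{\tau,\rho}$, where $|w|\lesssim r^{3/4}$. The
integrand in \eqref{NR} is $-bw/r'^2$. Differentiating in $t$, we find by
induction that $z=\partial_t^jw$ is $C^1$, satisfies the same identities as $w$,
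and obeys $|z|\lesssim_jr^{-\beta}$ with $\beta=j-\frac34$. Let $j\ge1$ and
$A=\sup r^\beta|z|$. Then \eqref{NR} gives $|z_r|\le bAr^{-\beta-1}/(\beta+1)$.
Integrating from $r=\infty$, we get $A\le bA/(\beta(\beta+1))$. Thus $z=0$ for
large $j$, and $q$ is a polynomial in $t$.

Let $g(r)t^n$ be its leading term. Then $g_{ss}=a^2g$ and
$|g|\lesssim r^{1/4-n}$ for large $r$. Hence $g=cr^{-a}$ and $n\le a+\frac14$,
which means $n\le a$. Subtracting $cp_n$ and repeating proves the claim.

The function $p_n$ is homogeneous of degree $n-a$, which is at most $-\frac12$
if $n<a$. Letting $r\to0$ in $\Gamma$ proves (i). For (ii), note that
$r^ap_n\to t^n$ as $r\to0$, while $r^aq\to0$ because $a>\frac54$.
\end{proof}

\section{Profile decomposition}

In Sections 3 and 4, $u$ is a radial solution satisfying \eqref{hyp}, and
constants may depend on $u$.

\subsection{The radiation term}
Let $f=r^{-3/2}(v-b-mr^2)q$. It is continuous, and
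$\|f(t)\|_{L^2(R,\infty)}\lesssim R^{-1}+m$. Integrating \eqref{oned} along
characteristics, we obtain for $R\ge2|t'-t|$
\begin{equation}\label{transp}
\big\|\phi_\pm(t',\cdot)-\phi_\pm\big(t,\cdot\pm(t'-t)\big)\big\|_{L^2(R,\infty)}
\lesssim|t'-t|\,(R^{-1}+m).
\end{equation}

Suppose $T_+<\infty$. By \eqref{transp} and the continuity of translations,
$\phi_\pm(t)$ converges in $L^2(R,\infty)$ as $t\to T_+$, for every $R>0$. Also
$u(t)-u_0$ converges in $L^2$. So $\vec u(t)$ has a weak limit
$\vec u_{\rad}\in\HH_m$. We set $\vec u(T_+)=\vec u_{\rad}$, and \eqref{transp}
remains valid at this time.

For finite or infinite $T_+$, define
\[
\psi_+(t,r)=\int_0^tf(t',r+t-t')\,dt',\qquad
\psi_-(t,r)=-\int_t^{T_+}f(t',r+t'-t)\,dt' .
\]
By \eqref{oned} there are functions $G_\pm$ such that
\begin{equation}\label{split}
\phi_\pm(t,r)=G_\pm(t\pm r)+\psi_\pm(t,r).
\end{equation}
Extended by zero, they belong to $L^2(\R)$. Indeed $G_+=\phi_+(0,\cdot)$, and
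$G_-(T_+-r)=\phi_-(T_+,r)$ if $T_+<\infty$. If $T_+=\infty$, then $m=0$ and
$|\psi_-|\lesssim r^{-1/2}$, so letting $t\to\infty$ gives
$\|G_-\|_{L^2(-A,A)}\lesssim M$ for every $A$.

For $T_+=\infty$ we use Friedlander's radiation field \cite{Fr}, in the form of
\cite[Theorem 2.1]{DKMrad}: for each $G\in L^2(\R)$ there is a radial finite
energy free wave $u_L$ such that
\[
r^{\frac{d-1}2}\big(\partial_tu_L,\ \partial_ru_L,\ u_L/r\big)
-\big(G(r-t),\,-G(r-t),\,0\big)\to0\quad\text{in }L^2(dr)\text{ as }t\to\infty .
\]
We let $u_{\rad}$ be this wave for $G(x)=\frac12G_-(-x)$. In both cases we put
\[
\vec h=(h_0,h_1)=\vec u-\vec u_{\rad}.
\]

We shall take limits of rescalings $q_n(t,r)=q(\tau_n+\lambda_nt,\lambda_nr)$,
with $\lambda_n\to0$ if $T_+<\infty$. These are bounded in $L^\infty_tH^1_s$, and
$r\partial_tq_n$ is bounded in $L^\infty_tL^2_s$. So they are locally
equicontinuous, and a subsequence converges locally uniformly, together with
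$v_n=k\ast q_n^2$. Formula \eqref{split} rescales to
\begin{equation}\label{splitn}
\phi_{\pm,n}=\lambda_n^{1/2}G_\pm\big(\tau_n+\lambda_n(t\pm r)\big)+\psi_{\pm,n}.
\end{equation}
Here $\psi_{\pm,n}$ are the corresponding integrals of
$f_n=r^{-3/2}(v_n-b-m\lambda_n^2r^2)q_n$ over the rescaled lifespan. Along
characteristics issuing from a fixed compact set we have
$|f_n|\lesssim r^{-3/2}$, because $\lambda_nr\le T_++1$ there when $m=1$. By
dominated convergence, $\psi_{\pm,n}$ converges locally uniformly to the
integral formed from the limit, with no mass term.

\begin{proposition}\label{radiation}
For every $\delta>0$, as $t\to T_+$,
\[
\|\vec h(t)\|_{\HH(\delta\sigma(t),\infty)}
+\|\vec u_{\rad}(t)\|_{\HH(0,\sigma(t)/2)}\to0 .
\]
Moreover $q(t,\cdot+\log\sigma(t))\rightharpoonup0$ in $H^1(\R)$.
\end{proposition}

\begin{proof}
The statement on $\vec u_{\rad}$ is immediate from its definition. Let
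$t_n\to T_+$ and $\lambda_n=\sigma(t_n)$. Take $\tau_n=0$ if $T_+=\infty$, and
$\tau_n=T_+$ otherwise. A limit $q_\infty$ is defined for $t\ge0$ in the first
case and for $t\le0$ in the second. The first term in \eqref{splitn} tends
weakly to zero. Thus $\phi_{\pm,\infty}=\psi_{\pm,\infty}$, and $q_\infty$ is $C^1$.

At $t=0$ we have $q_\infty=0$, since $q_n(0)$ is a fixed element of $H^1(\R)$
translated to infinity. One of $\psi_{\pm,\infty}$ also vanishes at $t=0$, being
an integral over an empty interval. So the Cauchy data vanish, and $q_\infty=0$
for $r\ge|t|$ by (U). The extension of $q_\infty$ by zero therefore satisfies
\eqref{NR} on all of $\Pi$, with $F=v_\infty q_\infty$. Lemma \ref{harnack} gives
$q_\infty\equiv0$, and hence $\psi_{\pm,\infty}\equiv0$.

The time $t_n$ corresponds to $t=\pm1$, and the sequence was arbitrary. So for
$0<\delta<A$,
\begin{equation}\label{ss}
\sup_{\delta\sigma\le r\le A\sigma}|q(t,r)|
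+\|\phi_\pm(t,r)-G_\pm(t\pm r)\|_{L^2(\delta\sigma,A\sigma)}\to0 .
\end{equation}
This proves the weak convergence. It also shows that
$\phi_\pm-\phi_\pm^{\rad}\to0$ in $L^2(\delta\sigma,A\sigma)$. For $T_+=\infty$
this follows from the choice of $u_{\rad}$. For $T_+<\infty$ it follows because
$G_\pm$ and $\phi^{\rad}_\pm$ are fixed $L^2$ functions and $\sigma\to0$.

Now let $A\ge2$. We use \eqref{transp} with $R=A\sigma(t)$ to compare time $t$
with time $0$ if $T_+=\infty$, and with time $T_+$ otherwise. In the first case
the shifted initial data and $\phi^{\rad}_\pm$ both tend to zero in
$L^2(At,\infty)$. In the second case we use the continuity of translations. We
obtain
\[
\limsup_{t\to T_+}\|\phi_\pm-\phi_\pm^{\rad}\|_{L^2(A\sigma,\infty)}\lesssim A^{-1}.
\]
Both $q$ and $r^au_{\rad}$ tend to zero at $r=\delta\sigma$. We conclude by
letting $A\to\infty$ and applying \eqref{ext}.
\end{proof}

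\subsection{Nonlinear profiles}

\begin{definition}\label{defN}
The class $\NN_M$ consists of the non-radiative solutions of
$\LL q=(k\ast q^2)q$ on $\Pi$ such that $U=r^{-a}q$ satisfies
$\sup_t\|\vec U(t)\|_\HH\le M$ and, for every $R>0$,
\begin{equation}\label{virineq}
I_R'\ge\int\chi_Rr^2q_t^2\,ds+\mathcal R_R\qquad\text{in }\mathcal D'(\R).
\end{equation}
A \emph{critical element} is a member of $\NN_M$ with $q_t\not\equiv0$.
\end{definition}

The class is invariant under scaling, time translation and time reversal. Its
nonzero stationary members are solitons. By a \emph{profile of $u$ along
$t_n\to T_+$} we mean a locally uniform limit on $\Pi$ of a subsequence of
$q(t_n+\lambda_nt,\lambda_nr)$, where $\lambda_n/\sigma(t_n)\to0$.

\begin{lemma}\label{prof}
Every profile of $u$ belongs to $\NN_M$.
\end{lemma}

\begin{proof}
The rescaled lifespans exhaust $\R$. For each $A$ the intervals
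$[t_n-A\lambda_n,t_n+A\lambda_n]$ either shrink or move to infinity. So for each
$t$ the first term in \eqref{splitn} tends to zero strongly in $L^2_{loc}$. The
limit therefore satisfies \eqref{NR}, and $\nabla q_n(t)$ converges in
$L^2_{loc}(0,\infty)$. The bound by $M$ follows from Fatou's lemma.

We pass to the limit in the rescaled identity \eqref{vir}. The region $r<r_0$
contributes at most $r_0M^2$ to $I_R$, so $I_R$ converges for each $t$. By Lemma
\ref{err}, so does $\mathcal R_R$. Both are bounded uniformly in $n$ and $t$.
The mass term is $O(m\lambda_n^2)$. Fatou's lemma, applied to the remaining
term, gives \eqref{virineq}.
\end{proof}

The error in the decomposition will be measured by the bounded continuous
function
\[
\Phi(t)=\|\vec h(t)\|_\HH^2-D(h_0(t)).
\]

\begin{lemma}\label{bubbles}
Suppose that every profile of $u$ along $t_n\to T_+$ is stationary. Then, along
a subsequence, there are solitons $Q^1,\dots,Q^N$, each of which is a profile,
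and scales $\lambda_{1,n}\ll\dots\ll\lambda_{N,n}\ll\sigma(t_n)$ such that
\[
D(h_0(t_n))\to\sum_jD(Q^j),\qquad
\Big\|\vec h(t_n)-\sum_j\big(Q^j_{\lambda_{j,n}},0\big)\Big\|_\HH^2=\Phi(t_n)+o(1).
\]
\end{lemma}

\begin{proof}
Let $z_n=r^ah_0(t_n)$. Suppose we have found solitons $q^j=r^aQ^j$, $j\le N$, and
mutually divergent sequences $s_{j,n}=\log\lambda_{j,n}$ with
$z_n(\cdot+s_{j,n})\rightharpoonup q^j$. We start with $N=0$. Put
$g_n=z_n-\sum_jq^j(\cdot-s_{j,n})$. Then
\begin{equation}\label{pyth}
\|\nabla h_0(t_n)\|_2^2=\sum_j\|\nabla Q^j\|_2^2+\|\nabla(r^{-a}g_n)\|_2^2+o(1).
\end{equation}
Suppose $|g_n(s_n)|\ge c>0$ along a subsequence. Then $|s_n-s_{j,n}|\to\infty$ for
all $j$, and a subsequence of $z_n(\cdot+s_n)$ has a nonzero weak limit. By
Proposition \ref{radiation}, $e^{s_n}/\sigma(t_n)\to0$, and this limit is the
value at $t=0$ of a profile. So it is a further soliton.

By \eqref{low} and \eqref{pyth} the process stops. At that stage $g_n\to0$ in
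$L^\infty$, hence in $L^4(ds)$. As a function of $q$, the functional $D$ is
Lipschitz on bounded sets of $L^4(ds)$. Since the $s_{j,n}$ diverge from each
other, $D(h_0(t_n))\to\sum D(Q^j)=\sum\|\nabla Q^j\|_2^2$. We combine this with
\eqref{pyth} and order the scales.
\end{proof}

\section{Concentration Compactness}

We first average the two identities \eqref{vir} and \eqref{equi} in time, as Jia
and Kenig \cite{JK} did for local equations.

\begin{lemma}\label{average}
The averages of $\|h_1\|_2^2$ and of $\Phi$ over
$\{t':\sigma(t)\le\sigma(t')\le2\sigma(t)\}$ tend to zero as $t\to T_+$.
Moreover, $\|\vec h(t)\|_\HH^2-\frac12D(h_0(t))$ has a limit as $t\to T_+$.
\end{lemma}

\begin{proof}
Let $R=\sigma(t)/4$. By Proposition \ref{radiation}, up to errors $o(1)$ in
$\HH$, the pair $\vec h$ is supported in $r\le\delta\sigma$ and $\vec u_{\rad}$ is
supported in $r\ge\sigma/4$. Here $\delta>0$ is arbitrary. Also
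$\|\vec u\|_{\HH(R,2R)}\to0$. Since $k\in L^1$, the cross terms between the two
regions tend to zero. Thus
\begin{gather*}
\|\vec u\|_\HH^2=\|\vec h\|_\HH^2+\|\vec u_{\rad}\|_\HH^2+o(1),\qquad
D(u)=D(h_0)+D(u_{\rad})+o(1),\\
\int\chi_Rvq^2\,ds=D(h_0)+o(1).
\end{gather*}
The quantities $\|\vec u_{\rad}\|_\HH$, $D(u_{\rad})$ and $m\|u\|_2^2$ have limits.
So the last assertion follows from conservation of energy.

Now differentiate $I=I_{R(t)}$ and $J=J_{R(t)}$. The terms containing a
derivative of the cutoff, in $s$ or in $t$, are
$O(\|\vec u\|_{\HH(R,2R)}^2)=o(1)$. The mass terms are $O(m\sigma^2)=o(1)$. Lemma
\ref{err} and the weak convergence in Proposition \ref{radiation} give
$\mathcal B_{R(t)}(q(t))\to0$. Hence
\[
I'=\|h_1\|_2^2+o(1),\qquad (2I-J)'=\Phi+o(1).
\]
For every $\delta>0$ we have
$|I|+|J|\lesssim\delta\sigma M^2+\sigma\|\vec u\|^2_{\HH(\delta\sigma,\sigma/2)}$.
So $I$ and $J$ are $o(\sigma)$, and integration completes the proof.
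\end{proof}

\begin{proof}[Proof of Theorem \ref{alld}{\rm(i)}]
We use the following diagonal principle: if $\{|g|>\eta\}$ has density zero for
every $\eta>0$, then $g(t)\to0$ outside a set of density zero. For $t$ near
$T_+$ let
\[
g(t)=\sup_{0<\rho\le\sigma(t)/2}\ \frac1{2\rho}\int_{t-\rho}^{t+\rho}\|h_1(t')\|_2^2\,dt' .
\]
By Lemma \ref{average} and the weak type $(1,1)$ maximal inequality, $g\to0$
outside a set $\mathcal E_1$ of density zero. Let $t_n\to T_+$ outside
$\mathcal E_1$, and let $\lambda_n/\sigma(t_n)\to0$. For every $A$ the rescalings
satisfy
\[
\int_{-A}^A\int_{r\le A}r^2(\partial_tq_n)^2\,ds\,dt\le4Ag(t_n)+o(1)\to0 .
\]
So all profiles along $t_n$ are stationary, and Lemma \ref{bubbles} applies. In
particular $\liminf\Phi\ge0$ outside $\mathcal E_1$. Since $\Phi$ is bounded and
its averages tend to zero, so do the averages of $|\Phi|$. Hence $\Phi\to0$
outside a set $\mathcal E\supset\mathcal E_1$ of density zero, and Lemma
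\ref{bubbles} gives \eqref{seq}. If $T_+<\infty$ and $N=0$, then $\vec u(t_n)$
converges in $\HH_m$, which contradicts (L1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{thr}]
Conservation of energy and \eqref{sharp} show that $\vec u$ is bounded in $\HH$.
There is nothing to prove if $m=1$ and $T_+=\infty$, so we may assume
\eqref{hyp}. Each $Q^j$ in \eqref{seq} is a weak limit of rescalings of $u(t_n)$.
By \eqref{low} we must have $N=0$. Thus $T_+=\infty$, and (L2) gives scattering.
For the last assertion, $y=\|\nabla u(t)\|_2^2$ is continuous and satisfies
$\frac12y-\frac14\|\nabla W\|_2^{-2}y^2\le E<\frac14\|\nabla W\|_2^2$. So $y$ stays
below $\|\nabla W\|_2^2$ by a fixed amount.
\end{proof}

\begin{proposition}\label{reduce}
Assume \eqref{fin}. If $\NN_M$ contains no critical element, then the conclusion
of Theorem \ref{alld}{\rm(ii)} holds.
\end{proposition}

\begin{proof}
By Lemma \ref{prof}, Lemma \ref{bubbles} applies to every sequence $t_n\to T_+$.
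By \eqref{fin}, the bounded continuous function $D(h_0(t))$ has only finitely
many limit points as $t\to T_+$. So it converges. By Lemma \ref{average},
$\|\vec h(t)\|_\HH$ and $\Phi(t)$ also converge, and the limit of $\Phi$ is zero.
Thus \eqref{seq} holds along a subsequence of every sequence $t_n\to T_+$.

Fix one representative of each scaling class in \eqref{fin}. For each $t$ near
$T_+$ we can then choose an ordered list of representatives and scales for which
the error and the ratios $\lambda_j/\lambda_{j+1}$ are less than $\eta(t)$, where
$\eta(t)\to0$. By continuity of $\vec h$ and $\sigma$, the same list works on an
open interval $O_t\ni t$, of length at most $\sigma(t)/2$.

Consider two sequences of such lists whose sums differ by $o(1)$ in $\dot H^1$.
Taking weak limits at each of their scales shows that eventually they have the
same length and the same representatives in the same order, and that the ratios
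of corresponding scales tend to one. This applies to the lists attached to
overlapping intervals $O_t,O_{t'}$ as $t,t'\to T_+$. By connectedness, $N$ and
$Q^1,\dots,Q^N$ are independent of $t$ near $T_+$. Averaging the numbers
$\log\lambda_j$ with a partition of unity subordinate to $\{O_t\}$ gives
continuous scales with the required properties. As before, (L1) gives $N\ge1$ if
$T_+<\infty$.
\end{proof}

\section{Extinction of the critical element}

By Proposition \ref{reduce}, the following Liouville theorem implies Theorem
\ref{alld}(ii). By Lemma \ref{class} it also implies Theorem \ref{main}.

\begin{proposition}\label{liouville}
Let $d\ge5$ and assume \eqref{fin}. Then every $q\in\NN_M$ is stationary.
\end{proposition}

\subsection{Decay outside the light cone}
On $\Gamma$ we use the coordinates $s$ and $y=t/r=\cos\theta$, $0\le\theta\le\pi$.
In these coordinates $r\partial_r=\partial_s-y\partial_y$, and
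\[
\LL q=q_{\theta\theta}+a^2q-\partial_s(q_s-2yq_y),\qquad q_s-2yq_y=rq_r-tq_t .
\]
Let $q$ be a non-radiative solution of $\LL q=F$ on $\Gamma$. For odd $d$ put
$\gamma=0$. For even $d$ put
\[
\gamma(s)=-\frac1{\pi a}\int_0^\pi(q_s-2yq_y)\,Z\,d\theta .
\]
Since $yT_a'-aT_a$ has degree less than $a$, the solution $q=Z$ has $\gamma=1$.
We test the equation against $Z=\cos a\theta$. There are no boundary terms,
because $q_\theta=-q_y\sin\theta$ and $Z_\theta$ vanish at $\theta=0,\pi$. This
gives
\begin{equation}\label{gamma}
\gamma'(s)=\frac1{\pi a}\int_0^\pi FZ\,d\theta ,
\end{equation}
first in distributions and then classically. The formula holds trivially for
odd $d$.

For a bounded function $g\ge0$ on $\R$ let
$g^*(s)=\sup_{s'}e^{-|s-s'|/4}g(s')$. Note that $g\le g^*=g^{**}$.

\begin{lemma}\label{lin}
Suppose $q$ and $F$ are bounded on $\Gamma$. Let
$\beta(s)=\sup_\theta|q-\gamma Z|$ and $\bar F(s)=\sup_\theta|F|$. Then
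$\beta^*\le C(d)\bar F^*$.
\end{lemma}

\begin{proof}
By \eqref{grad}, $\gamma$ and $\beta$ are bounded. If the lemma fails, then by
scaling and linearity there are solutions with $\beta_n^*(0)=1$ and
$\bar F_n^*(0)\to0$. Choose $s_n$ with $\beta_n(s_n)\ge\frac12e^{|s_n|/4}$,
translate by $s_n$, and divide by $e^{|s_n|/4}$. We obtain solutions with
\[
\beta_n(0)\ge\tfrac12,\qquad \beta_n\le e^{|s|/4},\qquad \bar F_n\le o(1)e^{|s|/4}.
\]
Subtracting $\gamma_n(0)Z$, we may assume $\gamma_n(0)=0$. Then \eqref{gamma} gives
$|\gamma_n|\le o(1)e^{|s|/4}$, and so $|q_n|\le2e^{|s|/4}$. By (C) and Lemma
\ref{free}(i), a subsequence converges in $C^1_{loc}(\Gamma)$ to a multiple of
$Z$. The limit has $\gamma(0)=0$, so it vanishes. This contradicts
$\beta_n(0)\ge\frac12$.
\end{proof}

\begin{lemma}\label{gap}
If $q\in\NN_M$, then $|q|\lesssim_qr^{-1/4}$ on $\Gamma$.
\end{lemma}

\begin{proof}
Let $\kappa(s)=\sup_\theta|q|$ and $\nu(s)=\sup_\theta v$.

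\emph{Step 1: $\kappa$, $\nu$ and $\gamma$ tend to zero as $s\to\infty$.}
Let $r_n\to\infty$. By (C), a subsequence of $q(r_nt,r_nr)$ converges in
$C^1_{loc}(\Pi)$ to a bounded non-radiative solution of $\LL q=(k\ast q^2)q$. Its
Cauchy data vanish, because $\vec U(0)\in\HH$. By (U) and Lemma \ref{harnack} the
limit is zero. The claim follows.

\emph{Step 2: reduction to a slowly varying $\gamma$.}
Lemma \ref{lin} gives $\kappa^*\le|\gamma|^*+C(\nu\kappa)^*$. By Step 1,
$(\nu\kappa)^*\le\eta\kappa^*+C_\eta e^{-s/4}$ for every $\eta>0$. Hence
\[
\kappa^*\le2|\gamma|^*+Ce^{-s/4}.
\]
If $e^{s/4}\gamma$ is bounded, the lemma follows. This covers odd $d$.

Suppose then that $d$ is even and $e^{s/4}\gamma$ is unbounded. The nondecreasing
function $e^{s/4}|\gamma|^*$ tends to infinity. So for large $s$ we have
$\kappa\le3|\gamma|^*$ and, by \eqref{gamma} and Step 1,
$|\gamma'|\le\frac18|\gamma|^*$.

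The supremum defining $|\gamma|^*(s)$ is attained at some $s'$. We have
$s'\to\infty$ as $s\to\infty$, because $e^{s/4}|\gamma|^*(s)\le e^{s'/4}|\gamma(s')|$.
Moreover $|\gamma|^*(s')=|\gamma(s')|$, so $|\gamma'(s')|\le\frac18|\gamma(s')|$. If
$s'\ne s$, maximality would give $|\gamma'(s')|=\frac14|\gamma(s')|$. Hence $s'=s$.
We conclude that there is $s_1$ such that
\[
\gamma\ne0,\qquad\kappa\le3|\gamma|,\qquad|\gamma'|\le\tfrac18|\gamma|
\qquad\text{on }[s_1,\infty).
\]
A second application of Lemma \ref{lin} gives, for $s\ge s_1$,
\begin{equation}\label{delta}
|q-\gamma Z|\le\delta(s)|\gamma(s)|,\qquad
\delta(s):=C\sup_{s'\ge s_1}e^{-|s-s'|/8}\nu(s')+Ce^{-s/8}.
\end{equation}
We take $C\ge1$, so that $\nu\le\delta$.

\emph{Step 3: the sign of the potential.}
We have $v\ge0$ and
$Z^2-\delta|Z|\ge\frac12Z^2-2\delta^21_{\{|Z|\le2\delta\}}$. The set
$\{\theta:|Z|\le2\delta\}$ has measure $O(\delta)$. So \eqref{gamma} and
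\eqref{delta} give
\begin{equation}\label{logg}
\pi a\,(\log|\gamma|)'\ge\int_0^\pi v\,(Z^2-\delta|Z|)\,d\theta
\ge\frac12\int_0^\pi vZ^2\,d\theta-C\delta^4 .
\end{equation}
Since $d\ge6$, we have $k(s-s')\lesssim e^{2(s'-s)}$. The triangle inequality in
$L^2(k(s-s')ds')$ gives
\[
\big|\sqrt{v(t,r)}-\sqrt{v(t',r)}\big|\lesssim r^{-1}\|U(t)-U(t')\|_2
\le M|t-t'|/r .
\]
Thus $\sqrt v$ is Lipschitz in $\theta$, uniformly in $s$, and $v\ge\nu/4$ on a
$\theta$-interval of length $c\sqrt\nu$. For every interval $O\subset[0,\pi]$ we
have $\int_O\cos^2a\theta\,d\theta\gtrsim|O|^3$. Therefore
\begin{equation}\label{fivehalf}
\int_0^\pi vZ^2\,d\theta\ge c\,\nu^{5/2}.
\end{equation}
Since $k$ is comparable to $e^{-2|s|}$, we also have $\nu(s)\lesssim\nu(s')$ for
$s\le s'\le s+1$. Consequently
\[
\delta(s)^4\lesssim\int_{s_1}^\infty e^{-|s-s'|/2}\nu(s')^4\,ds'+e^{-s/2},
\qquad \int_{s_1}^{s}\delta^4\lesssim1+\int_{s_1}^{s}\nu^4 .
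\]
Integrating \eqref{logg} and using \eqref{fivehalf}, we find
\[
\pi a\log|\gamma(s)|\ge\int_{s_1}^s\big(c\nu^{5/2}-C\nu^4\big)\,ds'-C .
\]
The right side is bounded below, since $\nu\to0$. This contradicts $\gamma\to0$.
\end{proof}

\subsection{Decay beyond the outermost scale}
The exponent $\frac54$ below lies strictly between $1$ and $a$. The upper bound is
needed in Lemma \ref{free}(ii), and the lower bound in the virial argument.

\begin{lemma}\label{decay}
There are $\eta_0\in(0,a\|k\|_1^{-1/2})$ and $C$, depending only on $d$ and $M$,
with the following property. Let $q\in\NN_M$ and $\eps>0$, and suppose that
$|q|\le\eta_0$ for $r\ge1+\eps|t|$. Then on $\Pi$
\[
|q|+r|\nabla q|\le C\min(1,L/r)^{5/4},\qquad L(t,r):=1+\eps|t|+\eps r .
\]
\end{lemma}

\begin{proof}
The function $q$ is bounded, and $L/r$ increases at most by a factor $3$ along
the rays in \eqref{grad}. So it suffices to bound $K=\sup|q|(r/L)^{5/4}$. This
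quantity is finite, since $r/L\le1/\eps$.

If the lemma fails, there are $q_n$ and $\eps_n$ with $|q_n|\le1/n$ for
$r\ge1+\eps_n|t|$, and with $K_n\to\infty$. Choose $(t_n,r_n)$ at which
$|q_n|(r/L_n)^{5/4}\ge K_n/2$. Then $r_n/L_n(t_n,r_n)\to\infty$. Since
$\eps_nr_n\le L_n(t_n,r_n)$,
\[
L_n(t_n+r_nt,r_nr)\le L_n(t_n,r_n)\,(1+|t|+r).
\]
This has two consequences for $\hat q_n(t,r)=q_n(t_n+r_nt,r_nr)$. First,
$|\hat q_n|\le1/n$ on any compact subset of $\Pi$ for large $n$, so
$k\ast\hat q_n^2\to0$ locally uniformly. Second,
$\tilde q_n=\hat q_n/\hat q_n(0,1)$ satisfies
\[
|\tilde q_n|\le2\big((1+|t|+r)/r\big)^{5/4}.
\]
The function $\tilde q_n$ is a non-radiative solution of
$\LL\tilde q_n=(k\ast\hat q_n^2)\tilde q_n$. By (C), a subsequence converges to a
non-radiative solution of $\LL\tilde q=0$ with the same bound and with
$\tilde q(0,1)=1$. This contradicts Lemma \ref{free}(ii).
\end{proof}

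\subsection{The slow time limit}

\begin{proof}[Proof of Proposition \ref{liouville}]
\emph{Step 1: choice of scales.}
Let $\ell(T)$ be the least number $\ell\ge1$ such that $|q|\le\eta_0$ on
$[-T,T]\times[\ell,\infty)$. By Lemmas \ref{harnack} and \ref{gap},
\[
|q(t,r)|\lesssim\max(1,T/r)^B\,T^{-1/4}\qquad\text{for }|t|\le T.
\]
So the nondecreasing function $\ell$ is finite, and
$\ell(T)\lesssim T^{1-1/(4B)}$ for large $T$. Fix $\alpha\in(1-\frac1{4B},1)$ and
choose $T_n\ge n$ with
\[
\ell(T_n)T_n^{-\alpha}\ge\tfrac12\sup_{T\ge n}\ell(T)T^{-\alpha}.
\]
Put $\ell_n=2\ell(T_n)$ and $\eps_n=\ell_n/T_n$, so that $\eps_n\to0$. Define
\[
q_n(t,r)=q(\ell_nt,\ell_nr),\qquad z_n(\tau,r)=q_n(\tau/\eps_n,r)=q(T_n\tau,\ell_nr).
\]
Then $q_n\in\NN_M$, and the choice of $T_n$ gives
\begin{equation}\label{conf}
|z_n(\tau,r)|\le\eta_0\qquad\text{for }r\ge\max(1,|\tau|)^\alpha .
\end{equation}
Thus Lemma \ref{decay} applies to $q_n$ with $\eps=\eps_n$. For
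$|\tau|=\eps_n|t|\le A$ it gives
\begin{equation}\label{dom}
|q_n|+r|\nabla q_n|\le C_A\min(1,r^{-1}+\eps_n)^{5/4}.
\end{equation}

\emph{Step 2: the virial bound.}
Let $X=L^2(r^2ds)$ and $R_n=1/\eps_n$, and put
\[
\xi_n=\sqrt{\chi_{R_n}}\,\partial_\tau z_n,\qquad
\zeta_n=\sqrt{\chi_{R_n}}\,\partial_sz_n .
\]
By \eqref{dom}, for $|\tau|\le A$ we have $|\zeta_n|\le C_A\min(1,r^{-5/4})$, and
this majorant belongs to $X$. By \eqref{dom} and Lemma \ref{err}, the remainder
$\mathcal R_{R_n}$ for $q_n$ is $O_A(\eps_n^{5/2})$. Dividing \eqref{virineq} by
$\eps_n^2$, we obtain
\begin{equation}\label{slow}
-\frac d{d\tau}\langle\xi_n,\zeta_n\rangle_X\ge\|\xi_n\|_X^2-C_A\eps_n^{1/2},
\qquad|\tau|<A .
\end{equation}
Testing with $\varphi^2$, where $\varphi\in C_c^\infty(-A,A)$, gives
\[
\int\varphi^2\|\xi_n\|_X^2\,d\tau\le C_A\int|\varphi\varphi'|\,\|\xi_n\|_X\,d\tau+o(1).
\]
By the Cauchy-Schwarz inequality, $\xi_n$ is bounded in $L^2_{loc}(\R;X)$. In the
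original variables this implies
\[
\int_{-T_n}^{T_n}\int_{r\le T_n}r^2q_t^2\,ds\,dt\lesssim\ell_n^2/T_n .
\]
If $\ell$ is bounded, then $q_t\equiv0$ and we are done. From now on we assume
$\ell(T)\to\infty$ and derive a contradiction.

\emph{Step 3: the limit is a curve of solitons.}
The functions $z_n$ are bounded in $L^\infty_\tau H^1_s$, and $\partial_\tau z_n$ is
bounded in $L^2_{loc}(\Pi)$. So a subsequence converges locally uniformly to some
$z$, and $\xi_n\rightharpoonup z_\tau$ in $L^2_{loc}(\R;X)$. We have
\begin{equation}\label{zeq}
\eps_n^2r^2\partial_\tau^2z_n-\partial_s^2z_n+a^2z_n=(k\ast z_n^2)z_n .
\end{equation}
Hence $z(\tau)$ solves \eqref{stat} for every $\tau$. It is either zero or
corresponds to a soliton with $\|\nabla Q\|_2\le M$.

Test \eqref{zeq} with $\varphi z_n$, where $\varphi\in C_c^\infty(\Pi)$. The first
term contributes $O(\eps_n^2)$. Comparing with the same identity for $z$, we get
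$\iint\varphi(\partial_sz_n)^2\to\iint\varphi z_s^2$. So $\partial_sz_n\to z_s$ in
$L^2_{loc}(\Pi)$. By the majorant of Step 2, $\zeta_n\to z_s$ strongly in
$L^2_{loc}(\R;X)$. Using weak lower semicontinuity on the right of \eqref{slow},
we obtain
\begin{equation}\label{limvir}
-\frac d{d\tau}\langle z_\tau,z_s\rangle_X\ge\|z_\tau\|_X^2
\qquad\text{in }\mathcal D'(\R).
\end{equation}

Since $\ell_n\to\infty$ and $q(0,r)\to0$ as $r\to\infty$, we have $z(0)=0$. For
large $n$ we have $\ell(T_n)>1$, so by minimality $|q(t,\ell(T_n))|=\eta_0$ for
some $|t|\le T_n$. Hence $|z(\tau_0,r=\frac12)|=\eta_0$ for some $0<|\tau_0|\le1$.
After reversing time, we may assume $\tau_0>0$.

\emph{Step 4: convexity.}
Let $(\tau_1,\tau_2)$, with $0\le\tau_1<\tau_2\le\infty$, be the component of the
open set $\{\tau:z(\tau)\not\equiv0\}$ that contains $\tau_0$. Translates of a
fixed nonzero element of $H^1(\R)$ can converge locally uniformly to a nonzero
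limit only if the translation parameters converge. So by \eqref{fin} the scaling
class of $z(\tau)$ is locally constant on $(\tau_1,\tau_2)$. Hence
\[
z(\tau,s)=p\big(s-\log\lambda(\tau)\big)
\]
on this interval, with one solution $p\ne0$ of \eqref{stat} and a continuous
function $\lambda>0$.

Near any given $\tau$, choose a test function $\varphi$ with
$\int p'(s-\log\lambda(\tau))\varphi(s)\,ds\ne0$. By the inverse function theorem,
$\lambda$ is locally a $C^1$ function of $\int z\varphi\,ds$. Thus
$\lambda\in H^1_{loc}$, and
\[
z_\tau=-\frac{\lambda'}\lambda z_s,\qquad \|z_s\|_X^2=\lambda^2\|p'\|_X^2,
\qquad 0<\|p'\|_X<\infty .
\]
Now \eqref{limvir} reads $(\lambda\lambda')'\ge\lambda'^2$. We test it with
$\varphi/\lambda$, where $0\le\varphi\in C_c^\infty(\tau_1,\tau_2)$; this is allowed
by density in $H^1$. The result is $-\int\lambda'\varphi'\,d\tau\ge0$. So $\lambda$
is convex.

By \eqref{low}, $\|p\|_\infty>\eta_0$. Passing to the limit in \eqref{conf}, we
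therefore get
\begin{equation}\label{sub}
\lambda(\tau)\lesssim\max(1,\tau)^\alpha .
\end{equation}
At a finite endpoint of $(\tau_1,\tau_2)$ the function $z$ vanishes and $\lambda$
stays bounded, so $\lambda\to0$ there. In particular $\lambda(\tau_1+)=0$. By
convexity, $\lambda(\tau)/(\tau-\tau_1)$ is positive and nondecreasing. If
$\tau_2<\infty$, this contradicts $\lambda(\tau_2-)=0$. If $\tau_2=\infty$, it
contradicts \eqref{sub}, since $\alpha<1$.

This proves Proposition \ref{liouville}, and with it Theorems \ref{main} and
\ref{alld}.
\end{proof}

\end{document}
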